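\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{case}{Case}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bdy}{\partial}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\spread}{\operatorname{spread}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}

\begin{document}

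\title{The triangulation complexity of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of tetrahedra needed to triangulate the exterior of a non-split alternating link is comparable to the crossing number of the link. The same is true of the double branched cover, and all constants are explicit. Both bounds come from a general inequality. If a rational homology sphere has a triangulation with $n$ tetrahedra, then any two of its Heegaard Floer correction terms differ by at most $3n/2$. The inequality also bounds the complexity of surgeries on arbitrary knots, and the crossing numbers of satellites of alternating knots.
\end{abstract}

\maketitle

\section{Introduction}
\label{Sec:Intro}

The \emph{triangulation complexity} $\Delta(M)$ of a compact three-manifold $M$ is the least number of tetrahedra in a triangulation of $M$. When $M$ has boundary we use ideal triangulations. This number measures the size of the input to almost every algorithm in the subject. Nevertheless it is hard to estimate, because a lower bound must rule out every triangulation at once.

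Even up to a universal multiplicative constant, $\Delta$ is understood for only a few classes of manifolds. These include elliptic and sol manifolds~\cite{LP:Elliptic} and Seifert fibred spaces with boundary~\cite{Jackson}. For closed fibred hyperbolic manifolds it is known up to constants that depend on the fibre~\cite{LP:Fibred}. The elliptic case rests on a theorem of Lackenby and Schleimer~\cite{LS}, who find a core curve of a lens space within a bounded subdivision of any triangulation.

For hyperbolic manifolds the standard lower bound is the volume. Alternating links show how much this can miss. A diagram with $c$ crossings yields a triangulation of the exterior with $4c$ tetrahedra. However, the volume is comparable only to the number of twist regions~\cite{Lackenby:Volume}, which may be far smaller than $c$. One would like to know whether long twist regions can be triangulated more cheaply than the diagram suggests. We show that they cannot. We write $c(L)$ for the crossing number of a link $L$ in $S^3$, and $X_L$ for its exterior.

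\begin{theorem}
\label{Thm:Exterior}
Suppose that $L$ is a non-trivial, non-split, alternating link. Then
\[
c(L)/26 \leq \Delta(X_L) \leq 4\,c(L).
\]
If $L$ is a knot, then $26$ may be replaced by $21$.
\end{theorem}

This may be read as a three-dimensional form of Tait's first conjecture. A reduced alternating diagram is the smallest diagram of its link~\cite{Kauffman, Murasugi, Thistlethwaite}; up to a constant, it also gives the smallest triangulation.

There is a companion result for closed manifolds. Let $\Sigma(L)$ be the double cover of $S^3$ branched over $L$. Let $\Delta(S^3, L)$ be the least number of tetrahedra in a triangulation of $S^3$ having $L$ in its one-skeleton.

\begin{theorem}
\label{Thm:Cover}
Suppose that $L$ is a non-trivial, non-split, alternating link. Then
\[
c(L)/12 \leq \Delta(\Sigma(L)) \leq 2\,\Delta(S^3, L) \leq 26\,c(L).
\]
\end{theorem}

The manifolds $\Sigma(L)$ include many hyperbolic, toroidal and Seifert fibred manifolds. In particular they include the lens spaces. Suppose that $p/q > 1$ has continued fraction $[a_0, \ldots, a_k]$, with all $a_i$ positive and $a_k \geq 2$. Taking $L$ to be a two-bridge link gives
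\begin{equation}
\label{Eqn:Lens}
\Delta(L(p,q)) \geq (a_0 + \cdots + a_k)/12.
\end{equation}
Lackenby and Purcell~\cite{LP:Elliptic} proved this with a very small universal constant in place of $1/12$. Most of the bound survives when the unknot is replaced by an arbitrary knot.

\begin{theorem}
\label{Thm:Surgery}
Suppose that $K$ is a knot in $S^3$, of genus $g$. Suppose that $p/q = [a_0, \ldots, a_k] > 1$ is as above. Let $Y$ be the result of $\pm p/q$ surgery on $K$. Then
\[
\Delta(Y) \geq \frac{a_1 + \cdots + a_k}{12} - 2
\qquad \text{and} \qquad
\Delta(Y) \geq \frac{a_0 + \cdots + a_k}{12} - \frac{4g}{3}.
\]
\end{theorem}

The first of these does not depend on $K$ at all. We also obtain a statement that does not mention triangulations.

\begin{corollary}
\label{Cor:Satellite}
Suppose that $K'$ is a satellite knot whose companion $K$ is hyperbolic and alternating. Then $c(K') \geq c(K)/84$.
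\end{corollary}

Our starting point is the search for core curves in~\cite{LS}. A core of a lens space is a knot some multiple of which bounds a disc. It is difficult to locate in a triangulation, and most manifolds contain no such knot. We therefore ask for less, but ask it of every homology class. We look for a knot in the given class, of any knot type, some multiple of which bounds a surface of controlled Euler characteristic. Such a knot can be read off from the triangulation. (See Definition~\ref{Def:Spanning} for the terminology.)

\begin{theorem}
\label{Thm:Genus}
Suppose that $M$ is a compact connected three-dimensional submanifold of a rational homology sphere. Suppose that $M$ has a triangulation with $n$ tetrahedra. Then every non-zero torsion class in $H_1(M)$ is represented by a knot having a rational Seifert surface $F$, of some degree $r$, with
\[
1 - \chi(F)/r \leq 3n/2.
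\]
\end{theorem}

We have no control over the knot type. This does not matter, because Ni and Wu~\cite{NW:Genus} give a lower bound for $1 - \chi(F)/r$ that depends only on the homology class. Their bound is in terms of the correction terms $d(Y, \fs)$ of Ozsv\'ath and Szab\'o~\cite{OS:Graded}. Combining the two gives our main technical result.

\begin{theorem}
\label{Thm:Correction}
Suppose that $Y$ is an oriented rational homology sphere and that $M \subset Y$ is a compact connected three-dimensional submanifold. Suppose that $x \in H_1(Y)$ is the image of a torsion class in $H_1(M)$. Then, for every $\fs \in \Spinc(Y)$,
\[
|d(Y, \fs + \PD(x)) - d(Y, \fs)| \leq \tfrac{3}{2} \Delta(M).
\]
In particular, any two correction terms of $Y$ differ by at most $\frac{3}{2}\Delta(Y)$.
\end{theorem}

It remains to see that the correction terms of $\Sigma(L)$ are widely spread. We show that, for each $x$, there is a difference as above that is at least a sum of non-negative terms, one for each crossing. When we average over $x$, each crossing contributes at least $1/8$.

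\subsection{Other work}

The closest precursor is due to Jaco, Rubinstein and Tillmann~\cite{JRT}. They bound $\Delta$ below using the canonical normal surface dual to a class with $\ZZ/2\ZZ$ coefficients. Ni and Wu~\cite{NW:Z2} combined that method with correction terms; the idea of bounding $\Delta$ by correction terms is theirs. Hobkirk and Spreer~\cite{HS} study the lens spaces $L(3n,1)$ using a canonical folded surface with $\ZZ/3\ZZ$ coefficients. These methods can give exact answers, but they need classes of very small order. The first homology of $\Sigma(K)$ has odd order for every knot $K$, and its order may be a large prime. The construction in Section~\ref{Sec:Construction} extends the canonical surfaces to classes of every order, with a bound that does not depend on the order.

The least rational genus of a homology class was introduced by Turaev~\cite{Turaev}; see also Calegari and Gordon~\cite{CG}. Cha~\cite{Cha} proved that the Cheeger--Gromov $\rho$--invariants are bounded linearly by $\Delta$, and used this to estimate $\Delta(L(n,1))$. Theorem~\ref{Thm:Correction} is a counterpart of his inequality in Floer homology. The use of orientations of the Tait graph in Section~\ref{Sec:Flows} follows Greene~\cite{Greene}. For arbitrary companions, Lackenby~\cite{Lackenby:Satellite} proved Corollary~\ref{Cor:Satellite} with $10^{13}$ in place of $84$.

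\subsection{Outline of paper}

We work in the PL category. Homology has integer coefficients unless stated otherwise.

In Section~\ref{Sec:Weights}, we encode a torsion class by small rational weights on the edges of a triangulation. In Section~\ref{Sec:Spanning}, we define spanning surfaces and explain how to band them together. In Section~\ref{Sec:Construction}, we turn weights into surfaces and prove Theorem~\ref{Thm:Genus}. In Section~\ref{Sec:Correction}, we deduce Theorem~\ref{Thm:Correction}.

In Section~\ref{Sec:Flows}, we estimate the correction terms of $\Sigma(L)$ using flows on the Tait graph. In Section~\ref{Sec:Alternating}, we prove Theorems~\ref{Thm:Exterior} and~\ref{Thm:Cover}. In Section~\ref{Sec:Surgery}, we treat surgeries and satellites.

\subsection{The role of Floer homology in this paper}

The proof of Theorem~\ref{Thm:Genus} is elementary. The lower bounds in Theorems~\ref{Thm:Exterior} and~\ref{Thm:Cover} use Floer homology only through two published results, stated below as Theorems~\ref{Thm:NiWu} and~\ref{Thm:OS}. Theorem~\ref{Thm:Surgery} also uses the surgery formula for correction terms.

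The method has limits. It needs torsion in homology, so it does not determine $\Delta$ for all hyperbolic manifolds. It also does not give exact values. Matveev~\cite{Matveev}, and Jaco and Rubinstein~\cite{JR}, conjecture that $\Delta(L(p,q)) = a_0 + \cdots + a_k - 3$ when $p > 3$. Inequality~\eqref{Eqn:Lens} falls short of this by a factor of about twelve.

\section{Triangulations and weights}
\label{Sec:Weights}

Throughout, $M$ is a compact connected oriented three-manifold.

\begin{definition}
A \emph{triangulation} $\calT$ of $M$ is a finite collection of tetrahedra, with their faces identified in pairs, such that $M$ is recovered by deleting small open neighbourhoods of some of the vertices. The deleted vertices are \emph{ideal}; there is one for each component of $\bdy M$.
\end{definition}

We allow any number of vertices that are not ideal, and we do not require $\calT$ to be simplicial. Thus our lower bounds hold for all of the usual kinds of closed and ideal triangulation.

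Let $M^\circ \subset M$ be the result of deleting neighbourhoods of all of the vertices. So $H_1(M^\circ) = H_1(M)$. Let $P$ be the spine of $M^\circ$ dual to $\calT$. It has a vertex for each tetrahedron, an edge for each triangle, and a two-cell for each edge of $\calT$. The orientation of $M$ identifies two-chains on $P$ with one-cochains on $\calT$, and one-chains on $P$ with two-cochains on $\calT$. Under these identifications the boundary map of $P$ becomes the coboundary map $\delta$ of $\calT$.

\begin{definition}
A \emph{weight} is a rational one-cochain $w$ on $\calT$ such that $\delta w$ is integral. Thus $\delta w$ is an integral one-cycle in $P$. Its class in $H_1(M)$ is the \emph{class} of $w$.

A weight is \emph{reduced} if $|w(e)| \leq 1/2$ for every edge $e$, and $w$ vanishes on some maximal tree in the one-skeleton of $\calT$.
\end{definition}

\begin{lemma}
\label{Lem:Reduced}
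Every torsion class in $H_1(M)$ is the class of a reduced weight.
\end{lemma}

\begin{proof}
Represent the class by an integral one-cycle in $P$. Since the class is torsion, the cycle bounds a rational two-chain. This is a weight $w$ having the required class.

Choose a maximal tree. By adding the coboundary of a rational function on the vertices of $\calT$, we arrange that $w$ vanishes on the tree. This does not alter $\delta w$. Now subtract from each $w(e)$ a nearest integer. This alters $\delta w$ by the boundary of an integral two-chain, and so does not alter its class.
\end{proof}

Fix a reduced weight $w$. A triangle $f$ of $\calT$ is \emph{flat} if $\delta w(f) = 0$, and is \emph{singular} otherwise.

\begin{lemma}
\label{Lem:Local}
Suppose that $w$ is a reduced weight.
\begin{enumerate}
\item A singular triangle $f$ may be oriented so that $\delta w(f) = 1$. Then $w$ is non-negative on the three oriented sides of $f$.
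\item Each tetrahedron has zero, two or four singular faces. If we give these the boundary orientation, then $\delta w$ is $+1$ on half of them and $-1$ on the rest.
\item Suppose that a tetrahedron has four singular faces. Then $w$ vanishes on the edge shared by the two positive faces, and on the edge shared by the two negative faces. On the other four edges $|w| = 1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integer $\delta w(f)$ is a sum of three terms, each of absolute value at most $1/2$. So it is $0$ or $\pm 1$. If it is $1$ then no term is negative. This gives (1). Part (2) holds because $\delta \delta w = 0$.

For (3), note that the two positive faces induce opposite orientations on their common edge. By (1), $w$ is non-negative on that edge for both orientations, and so vanishes. The negative faces are similar. Each face now has one side of weight zero. The absolute weights of its other two sides sum to one, and so both equal $1/2$.
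\end{proof}

\section{Spanning surfaces}
\label{Sec:Spanning}

\begin{definition}
\label{Def:Spanning}
Suppose that $K$ is an oriented link in the interior of $M$. Suppose that $r$ is a positive integer. A \emph{spanning surface of degree $r$} for $K$ is a compact oriented surface $F$, equipped with a map to $M$, so that
\begin{itemize}
\item the interior of $F$ is embedded in $M - K$,
\item $\bdy F \to K$ is an orientation-preserving covering with $r$ sheets, and
\item near each point of $K$, the image of $F$ consists of $r$ half-discs that meet along a common diameter.
\end{itemize}
If $K$ is a knot and $F$ is connected, then $F$ is a \emph{rational Seifert surface}.
\end{definition}

Removing a regular neighbourhood of $K$ makes $F$ into a properly embedded surface in the exterior. Its boundary consists of coherently oriented parallel curves on each torus, and these cross each meridian $r$ times in total. So our rational Seifert surfaces are those of~\cite{NW:Genus}. Since $M$ is oriented, $F$ is also co-oriented. The co-orientations of the $r$ half-discs all turn the same way around $K$.

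\begin{lemma}
\label{Lem:Band}
Suppose that $F$ is a spanning surface of degree $r$ for $K$. Suppose that $\alpha$ is an arc joining distinct components of $K$, with interior disjoint from $K \cup F$. Then some oriented band sum of these components along $\alpha$ has a spanning surface $F'$ of degree $r$, with $\chi(F') = \chi(F) - r$. The surfaces $F$ and $F'$ agree outside of a small neighbourhood of $\alpha$. If $F$ has no closed components, then neither does $F'$.
\end{lemma}

\begin{proof}
Consider one end of $\alpha$. The arc leaves $K$ between two consecutive sheets of $F$. We rotate the $r$ sheets about $K$, without crossing $\alpha$, until they lie close together on the side opposite to $\alpha$. They now form a stack of parallel sheets, pinched together along $K$, and all having the same co-orientation. We do the same at the other end.

Choose a band along $\alpha$ that continues the stack at each end and that respects the orientation of $K$. The band then carries the co-orientation of one stack to that of the other. Take $r$ parallel copies of the band, pinched together along its two long sides. Attach these to the sheets of the two stacks, in order. The result is a spanning surface $F'$ for the band sum. It is obtained from $F$ by attaching $r$ one-handles.
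\end{proof}

\section{From weights to surfaces}
\label{Sec:Construction}

Suppose that $\calT$ has $n$ tetrahedra. The next result is the main construction of the paper.

\begin{proposition}
\label{Prop:Construction}
Suppose that $w$ is a reduced weight with $\delta w \neq 0$. Suppose that $r$ is a positive integer so that $rw$ is integral. Then there is an oriented link $K \subset M^\circ$, representing the class of $w$, and a spanning surface $F \subset M^\circ$ of degree $r$ for $K$, with the following properties.
\begin{enumerate}
\item $K$ has at most $n$ components.
\item $-\chi(F) \leq rn/2$.
\item $F$ crosses each edge $e$ of $\calT$ exactly $r|w(e)|$ times, always in the same direction. Every component of $F$ crosses some edge.
\item Each component of $K$ is joined to $\bdy M^\circ$ by an arc whose interior is disjoint from $K \cup F$.
\end{enumerate}
\end{proposition}

\begin{proof}
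We build $F$ over the edges, then the triangles, and then the tetrahedra. The neighbourhoods of the vertices are taken small enough to miss it.

Suppose that $e$ is an edge, oriented so that $m = rw(e) \geq 0$. Identify $e$ with $[0, m]$, when $m > 0$, and mark the $m$ half-integer points. Co-orient these in the direction of $e$. Note that $m \leq r/2$.

Suppose that $f$ is a flat triangle. There is an affine function on $f$, integral at the corners, whose change along each oriented side $e$ is $rw(e)$. We take its level sets at the half-integers. These are co-oriented normal arcs joining the marked points in pairs. Their number is the largest value of $r|w|$ on a side of $f$, and so is at most $r/2$.

Suppose that $f$ is singular. By Lemma~\ref{Lem:Local}(1) there are exactly $r$ marked points on the three sides of $f$, and their co-orientations all run the same way around $\bdy f$. We join each of them to the barycentre of $f$ by a straight arc. So $f$ contains $r$ arcs. The link $K$ will cross $f$ at its barycentre, in the direction given by the cycle $\delta w$.

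Now suppose that $t$ is a tetrahedron. Let $A(t)$ be the number of arcs in its four faces. We will extend these arcs across $t$ by a collection of $D(t)$ co-oriented discs, in such a way that
\begin{equation}
\label{Eqn:Local}
A(t)/2 - D(t) \leq r/2.
\end{equation}
Following Lemma~\ref{Lem:Local}(2), there are three cases.

\begin{case}
No face of $t$ is singular.
\end{case}

Here there is an affine function on $t$, integral at the corners, whose change along each edge is given by $rw$. Its level sets at the half-integers are normal triangles and squares. There are at most $r/2$ of them. Each has at most four sides, and so contributes at most one to the left-hand side of \eqref{Eqn:Local}.

\begin{case}
Two faces of $t$ are singular.
\end{case}

Let $u$ and $v$ be the barycentres of these faces. Away from $u$ and $v$, the arcs in $\bdy t$ fit together to form a co-oriented, and hence oriented, one-manifold. It has $r$ ends at $u$ and $r$ ends at $v$. As the two faces have opposite signs, all ends at one of these points are outgoing and all ends at the other are incoming. So we see $r$ paths from $u$ to $v$, disjoint away from their endpoints, and possibly some closed curves.

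There is a homeomorphism from $t$ to a round ball taking $u$ and $v$ to the poles and the $r$ paths to lines of longitude. We let $K \cap t$ be the axis of the ball. Each path cobounds a half-disc with the axis. Each closed curve lies between consecutive lines of longitude, so the closed curves bound disjoint discs that miss the half-discs. Thus $D(t) \geq r$. Also $A(t) \leq r + r + r/2 + r/2 = 3r$. This gives \eqref{Eqn:Local}.

\begin{case}
All four faces of $t$ are singular.
\end{case}

By Lemma~\ref{Lem:Local}(3), two opposite edges of $t$ have no marked points and the other four have $r/2$ each. Let $Q$ be a normal square separating the two unmarked edges, with $\bdy Q$ passing through the four barycentres. The arcs in $\bdy t$ form $r/2$ parallel copies of $\bdy Q$, pinched together at the barycentres. The signs of the faces alternate as we travel around $\bdy Q$.

Choose two disjoint arcs in $Q$, each joining a pair of consecutive barycentres. There are two ways to do this, and in either one each arc joins a positive face to a negative face. We let $K \cap t$ be these two arcs. They cut $Q$ into three discs. We replace each disc by $r/2$ parallel copies, pinched together along $K$. The co-orientation of the arcs in $\bdy t$ reverses at each barycentre. So it extends over these discs, with discs on opposite sides of $K$ oppositely co-oriented. Thus $r$ sheets meet along each arc of $K \cap t$, all turning the same way. We have $A(t) = 4r$ and $D(t) = 3r/2$, which again gives \eqref{Eqn:Local}.

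\medskip

The pieces of $K$ form an oriented link, which is homotopic to the cycle $\delta w$. The discs form a spanning surface $F$ of degree $r$ for $K$. Property (3) holds by construction. For (4), note that every component of $K$ passes through the barycentre of a singular triangle. The straight arc from the barycentre to a corner of that triangle has interior disjoint from $K \cup F$.

The points, arcs and discs above give a cell structure on $F$, once we add the vertices and edges lying in $\bdy F$. These added cells contribute $\chi(\bdy F) = 0$ to the Euler characteristic. Each arc is counted twice in the sum of the $A(t)$. Discarding the positive contribution of the marked points, we find that
\[
-\chi(F) \leq \sum_t \big( A(t)/2 - D(t) \big) \leq rn/2.
\]
This is (2).

Finally, we make the choices in Case 3 so as to minimise the number of components of $K$. Suppose that the two arcs in some tetrahedron belonged to different components. Making the other choice in that tetrahedron would join these components, contradicting minimality. So each tetrahedron meets at most one component of $K$. This is (1).
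\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Genus}]
By Lemma~\ref{Lem:Reduced} the given class is the class of a reduced weight $w$. As the class is non-zero, we have $\delta w \neq 0$. Let $K$ and $F$ be given by Proposition~\ref{Prop:Construction}. Let $\ell \leq n$ be the number of components of $K$.

Let $Z \subset M^\circ$ be the union of $\bdy M^\circ$ and the edges of a maximal tree on which $w$ vanishes. Then $Z$ is connected and is disjoint from $K \cup F$.

We claim that $F$ has no closed component. Such a component would cross some edge $e$, always in the same direction. The two ends of $e$ can be joined by a path in $Z$. This gives a loop having non-zero algebraic intersection number with a closed oriented surface. That cannot happen in a rational homology sphere.

By property (4), and since $Z$ is connected, there are $\ell - 1$ disjoint arcs that join one component of $K$ to each of the others, and whose interiors miss $K \cup F$. We apply Lemma~\ref{Lem:Band} to each arc. This produces a knot $K'$, homologous to $K$ in $M$, and a spanning surface $F'$ of degree $r$ with no closed components. Furthermore
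\[
-\chi(F') \leq rn/2 + r(\ell - 1) \leq r(3n/2 - 1).
\]
Each component $F_i$ of $F'$ is a rational Seifert surface for $K'$, of some degree $r_i \geq 1$. The degrees $r_i$ sum to $r$. So, for some $i$, we have $-\chi(F_i) \leq r_i(3n/2 - 1)$. This is the desired surface.
\end{proof}

\section{Correction terms}
\label{Sec:Correction}

Suppose that $Y$ is an oriented rational homology sphere. The group $H^2(Y)$ acts freely and transitively on $\Spinc(Y)$. Ozsv\'ath and Szab\'o~\cite{OS:Graded} assign to each $\fs \in \Spinc(Y)$ a rational number $d(Y, \fs)$, its \emph{correction term}. Reversing the orientation of $Y$ negates these numbers. So the quantity
\[
\spread(Y) = \max_{\fs} d(Y, \fs) - \min_{\fs} d(Y, \fs)
\]
does not depend on the orientation. We use the following result of Ni and Wu~\cite[Theorem~1.1]{NW:Genus}.

\begin{theorem}
\label{Thm:NiWu}
Suppose that $K$ is an oriented knot in a rational homology sphere $Y$. Suppose that $F$ is a rational Seifert surface for $K$, of degree $r$. Then, for every $\fs \in \Spinc(Y)$,
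\[
d(Y, \fs + \PD[K]) - d(Y, \fs) \leq 1 - \chi(F)/r. \qed
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{Thm:Correction}]
We may assume that $x \neq 0$. Apply Theorem~\ref{Thm:Genus} to a minimal triangulation of $M$ and to a torsion class mapping to $x$. The resulting knot and surface lie in $M$, and hence in $Y$. Theorem~\ref{Thm:NiWu} gives
\[
d(Y, \fs + \PD(x)) - d(Y, \fs) \leq \tfrac{3}{2}\Delta(M).
\]
The same argument, applied to $-x$ and $\fs + \PD(x)$, bounds the opposite difference. Taking $M = Y$ gives the last statement; that is,
\begin{equation}
\label{Eqn:Spread}
\spread(Y) \leq \tfrac{3}{2}\Delta(Y). \qedhere
\end{equation}
\end{proof}

When $M$ is the exterior of a link, the classes to which the theorem applies are detected by the linking form.

\begin{lemma}
\label{Lem:Linking}
Suppose that $B$ is a link in a rational homology sphere $Y$, with exterior $M$. Suppose that every component of $B$ has order at most two in $H_1(Y)$. Then every class in $2H_1(Y)$ is the image of a torsion class in $H_1(M)$.
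\end{lemma}

\begin{proof}
Let $x = 2y$, and let $z$ be a one-cycle in $M$ that represents $x$ in $Y$. Suppose that $B_i$ is a component of $B$. The linking form pairs $x$ with $[B_i]$ as it pairs $y$ with $2[B_i] = 0$. So the rational linking number of $z$ with $B_i$ is an integer. By adding meridians to $z$, we make all of these linking numbers vanish. This does not change the class of $z$ in $Y$. The linking numbers with the $B_i$ are coordinates on $H_1(M; \QQ)$. So $z$ is now torsion in $H_1(M)$.
\end{proof}

\section{Flows on the Tait graph}
\label{Sec:Flows}

Suppose that $L$ is a non-trivial, non-split, alternating link. Fix a reduced alternating diagram; it has $c(L)$ crossings~\cite{Kauffman, Murasugi, Thistlethwaite}. Let $G$ be one of its Tait graphs, with edge set $E$. So $G$ is connected, has no loops and no bridges, and has one edge for each crossing.

Orient the edges arbitrarily and give $\RR^E$ its standard inner product. We regard the edges as the standard basis vectors. A \emph{flow} is a vector $f \in \RR^E$ which is a one-cycle on $G$. Let $\pi$ be the orthogonal projection from $\RR^E$ to the space of flows. Let $\calF$ be the lattice of integral flows, and let $b$ be its rank. The dual lattice $\calF^*$ consists of the flows having integral inner product with all of $\calF$. Note that $\pi(\ZZ^E) \subset \calF^*$. A vector $\xi \in \calF^*$ is \emph{characteristic} if $\ip{\xi}{z} \equiv \ip{z}{z}$ modulo two, for all $z \in \calF$.

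Set $Y = \Sigma(L)$ and $H = \calF^*/\calF$. The next result is due to Ozsv\'ath and Szab\'o~\cite[Theorem~3.4]{OS:Branched}; see Greene~\cite{Greene} for the formulation in terms of flows.

\begin{theorem}
\label{Thm:OS}
The manifold $Y$ is a rational homology sphere. There is an identification of $H^2(Y)$ with $H$, and of $\Spinc(Y)$ with the set of characteristic vectors modulo $2\calF$, so that $[f] \in H$ acts by $[\xi] \mapsto [\xi + 2f]$. For one of the orientations of $Y$ we have
\[
d(Y, [\xi]) = \max_{z \in \calF} \frac{b - |\xi + 2z|^2}{4}. \qed
\]
\end{theorem}

For each edge $e$, taking the $e$--coordinate modulo one gives a homomorphism $H \to \QQ/\ZZ$. We write this as $x \mapsto x_e$. Define $\beta \colon \RR/\ZZ \to \RR$ by $\beta(s) = s(1-s)$, for $s \in [0,1]$. Note that
\begin{equation}
\label{Eqn:Beta}
\beta(s) = |s| - s^2 \qquad \text{for all } s \in [-1, 1].
\end{equation}

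We need a classical fact about rounding flows, going back to Tutte~\cite{Tutte}.

\begin{lemma}
\label{Lem:Round}
For every flow $f$ there is an integral flow $z$ with $|f_e - z_e| < 1$ for all $e$.
\end{lemma}

\begin{proof}
Consider the flows $z$ with $\lfloor f_e \rfloor \leq z_e \leq \lceil f_e \rceil$ for all $e$. Choose one having as many integral coordinates as possible. The edges with non-integral coordinates form a subgraph with no vertex of valence one. If this subgraph is non-empty then it contains a cycle. We may then push flow around the cycle until one more coordinate becomes integral, a contradiction.
\end{proof}

\begin{proposition}
\label{Prop:Crossings}
For every $x \in H$ there is some $\fs \in \Spinc(Y)$ so that
\[
d(Y, \fs + x) - d(Y, \fs) \geq \sum_{e \in E} \beta(x_e).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Round} we may represent $x$ by a flow $f \in \calF^*$ with $|f_e| < 1$ for all $e$. Choose $\sigma \in \{\pm 1\}^E$ so that $\sigma_e f_e = -|f_e|$ for all $e$. Set $\xi = \pi(\sigma)$.

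For any $z \in \calF$ we have $\ip{\xi}{z} = \sum_e \sigma_e z_e$, which has the same parity as $\sum_e z_e^2$. So $\xi$ is characteristic. Also, as the $z_e$ are integers,
\[
|\xi + 2z|^2 - |\xi|^2 = 4 \sum_e (\sigma_e z_e + z_e^2) \geq 0.
\]
Taking $\fs = [\xi]$, Theorem~\ref{Thm:OS} gives
\[
d(Y, \fs) = \frac{b - |\xi|^2}{4}
\qquad \text{and} \qquad
d(Y, \fs + x) \geq \frac{b - |\xi + 2f|^2}{4}.
\]
Since $f$ is a flow, $\ip{\xi}{f} = \ip{\sigma}{f}$. Therefore
\[
d(Y, \fs + x) - d(Y, \fs) \geq -\ip{\sigma}{f} - |f|^2 = \sum_e \big( |f_e| - f_e^2 \big).
\]
We finish by applying \eqref{Eqn:Beta}.
\end{proof}

We now average over $x$. Let $\ord(e)$ be the order of the image of the homomorphism $x \mapsto x_e$.

\begin{lemma}
\label{Lem:Average}
Suppose that $A$ is a subgroup of $H$ whose image under $x \mapsto x_e$ has order $N$. Then the mean of $\beta(x_e)$, over $x \in A$, is $(1 - N^{-2})/6$. This is at least $1/8$ if $N \geq 2$, and at least $4/27$ if $N \geq 3$.
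\end{lemma}

\begin{proof}
The mean is $\frac{1}{N} \sum_{j=0}^{N-1} \frac{j}{N}\big(1 - \frac{j}{N}\big) = \frac{N^2 - 1}{6N^2}$.
\end{proof}

\begin{lemma}
\label{Lem:Orders}
Every edge has $\ord(e) \geq 2$. The number of edges with $\ord(e) = 2$ is at most $2 \dim H_1(Y; \ZZ/2\ZZ)$.
\end{lemma}

\begin{proof}
The $e$--coordinate of $\pi(e) \in \calF^*$ is $\ip{\pi(e)}{e} = |\pi(e)|^2$. This is positive because $e$ is not a bridge. It is less than one because $e$ is not a loop. So $\ord(e) \geq 2$.

Suppose that $\ord(e) = 2$. Then $|\pi(e)|^2 = 1/2$. For any edge $e'$, the $e'$--coordinate of $\pi(e)$ equals the $e$--coordinate of $\pi(e')$, and so lies in $\frac{1}{2}\ZZ$. It follows that $\pi(e) = (e \pm e')/2$ for a single edge $e' \neq e$. Applying $\pi$ to this equation gives $\pi(e') = \pm \pi(e)$. Hence, for any two edges of order two, the supports of their projections are equal or disjoint.

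So the edges of order two lie in $k$ disjoint pairs, say, each pair being the support of a vector $\pi(e) = (e \pm e')/2$. Twice such a vector lies in $\calF$, but no non-empty sum of these $k$ vectors does. So they generate a subgroup of $H$ isomorphic to $(\ZZ/2\ZZ)^k$. As $H \cong H_1(Y)$, we have $k \leq \dim H_1(Y; \ZZ/2\ZZ)$.
\end{proof}

\begin{corollary}
\label{Cor:Spread}
$\spread(\Sigma(L)) \geq c(L)/8$.
\end{corollary}

\begin{proof}
By Lemmas~\ref{Lem:Average} and~\ref{Lem:Orders}, the mean of $\sum_e \beta(x_e)$ over $x \in H$ is at least $c(L)/8$. Apply Proposition~\ref{Prop:Crossings} to a class $x$ for which the sum is at least its mean.
\end{proof}

\section{Triangulations of alternating links}
\label{Sec:Alternating}

We keep the notation of Section~\ref{Sec:Flows}, and we write $c = c(L)$.

\begin{proof}[Proof of Theorem~\ref{Thm:Cover}]
Corollary~\ref{Cor:Spread} and \eqref{Eqn:Spread} give $c/8 \leq \frac{3}{2}\Delta(\Sigma(L))$. This is the first inequality. The second holds because a triangulation of $S^3$, with $L$ in its one-skeleton, lifts to $\Sigma(L)$.

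For the third, place a vertex at the midpoint of each edge of the diagram. At each crossing place a tetrahedron spanned by the four adjacent midpoints, so that its top edge is the over-strand and its bottom edge is the under-strand. The other four edges of the tetrahedron lie in the plane of the diagram. They cut off a polygon from each region, and these polygons have $4c$ sides in total. Cone each polygon from an interior point. The tetrahedra and polygons divide the rest of $S^3$ into two balls, each having $2c + 4c$ triangles in its boundary. Coning these gives a triangulation with $13c$ tetrahedra, and with $L$ in its one-skeleton.
\end{proof}

\begin{remark}
Correction terms are invariants of integral homology cobordism~\cite{OS:Graded}. So the lower bound $c/12$ holds for every manifold that is homology cobordant to $\Sigma(L)$.
\end{remark}

A triangulation of $X_L$ need not contain short meridians. So we cannot deduce Theorem~\ref{Thm:Exterior} by filling in the boundary. Instead we use Theorem~\ref{Thm:Correction} in its relative form.

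\begin{proof}[Proof of Theorem~\ref{Thm:Exterior}]
The upper bound is given by the standard triangulation of the exterior, which has four tetrahedra for each crossing and two vertices that are not ideal~\cite{Weeks}.

Set $n = \Delta(X_L)$. Let $B \subset Y = \Sigma(L)$ be the preimage of $L$, and let $M$ be the exterior of $B$. Then $M$ double covers $X_L$, so $\Delta(M) \leq 2n$.

Each component $L_i$ of $L$ bounds a Seifert surface in $S^3$, which we may take to be transverse to the other components. The preimage of this surface is a two-chain in $Y$ whose boundary is twice the lift of $L_i$. So Lemma~\ref{Lem:Linking} applies to $B$. Theorem~\ref{Thm:Correction} and Proposition~\ref{Prop:Crossings} now give
\begin{equation}
\label{Eqn:Even}
\sum_{e \in E} \beta(x_e) \leq 3n \qquad \text{for all } x \in 2H.
\end{equation}

Suppose first that $L$ is a knot. Then $H$ has odd order. So $2H = H$ and, by Lemma~\ref{Lem:Orders}, every edge has $\ord(e) \geq 3$. Averaging \eqref{Eqn:Even} with Lemma~\ref{Lem:Average} gives $4c/27 \leq 3n$. Hence $c \leq 21n$.

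Now suppose that $L$ has $\ell$ components. If $\ord(e) \geq 3$, then the image of $2H$ under $x \mapsto x_e$ is non-trivial. Averaging \eqref{Eqn:Even} shows that there are at most $24n$ such edges.

It remains to count the edges with $\ord(e) = 2$. Recall that $H_1(\Sigma(L); \ZZ/2\ZZ)$ has dimension $\ell - 1$. Also $H_1(X_L)$ has rank $\ell$, and it is a quotient of the first homology of the dual graph of a minimal triangulation. That graph has $n$ vertices and $2n$ edges. So $\ell \leq n + 1$. By Lemma~\ref{Lem:Orders} there are at most $2n$ edges of order two. In total, $c \leq 26n$.
\end{proof}

\begin{remark}
Suppose that $L$ is also hyperbolic. Theorem~\ref{Thm:Exterior} and~\cite{Lackenby:Volume} show that the ratio of $\Delta(X_L)$ to the volume of $X_L$ is comparable to the mean number of crossings in a twist region of a twist-reduced alternating diagram. So the lower bound given by volume has the correct order exactly when this mean is bounded.
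\end{remark}

\section{Surgeries and satellites}
\label{Sec:Surgery}

We orient $L(p,q)$ as $p/q$ surgery on the unknot. If $p/q = [a_0, \ldots, a_k] > 1$, then $L(p,q)$ is the double branched cover of a two-bridge link having a reduced alternating diagram with $a_0 + \cdots + a_k$ crossings. So Corollary~\ref{Cor:Spread} gives
\begin{equation}
\label{Eqn:LensSpread}
\spread(L(p,q)) \geq (a_0 + \cdots + a_k)/8.
\end{equation}

We now record two facts. In both, $p > q > 0$ are coprime, and the $\Spinc$ structures on a $p/q$ surgery are labelled in the standard way by the integers $i$ with $0 \leq i < p$.

\begin{fact}
\label{Fac:Recursion}
\cite[Proposition~4.8]{OS:Graded}
Let $p'$ and $i'$ be the reductions of $p$ and $i$ modulo $q$. Then
\[
d(L(p,q), i) = -\frac{1}{4} + \frac{(2i + 1 - p - q)^2}{4pq} - d(L(q,p'), i').
\]
\end{fact}

\begin{fact}
\label{Fac:Surgery}
\cite[Proposition~1.6 and Section~2]{NW:Cosmetic}
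Suppose that $K \subset S^3$ is a knot of genus $g$. There are non-negative integers $V_0, V_1, \ldots$, with $V_j - 1 \leq V_{j+1} \leq V_j$ and with $V_j = 0$ for $j \geq g$, so that
\[
d(S^3_{p/q}(K), i) = d(L(p,q), i) - 2 \max \big\{ V_{\lfloor i/q \rfloor}, V_{\lceil (p-i)/q \rceil} \big\}.
\]
\end{fact}

\begin{proof}[Proof of Theorem~\ref{Thm:Surgery}]
By replacing $K$ with its mirror image, if necessary, we may assume that $Y = S^3_{p/q}(K)$.

The last term in Fact~\ref{Fac:Surgery} lies between $-2g$ and $0$. So \eqref{Eqn:LensSpread} gives
\[
\spread(Y) \geq (a_0 + \cdots + a_k)/8 - 2g.
\]
The second inequality of the theorem now follows from \eqref{Eqn:Spread}.

For the first inequality we may assume that $q \geq 2$. We restrict $i$ to the $q$ consecutive integers beginning with $\lfloor (p-q)/2 \rfloor$. These lie between $0$ and $p - 1$. On this interval each of the two subscripts in Fact~\ref{Fac:Surgery} takes at most two values, and these are consecutive. So the last term there varies by at most two. Also $-2q \leq 2i + 1 - p - q < 0$ on this interval. So the quadratic term in Fact~\ref{Fac:Recursion} lies between $0$ and $q/p < 1$. Meanwhile $i'$ takes every value modulo $q$. Since $q/p' = [a_1, \ldots, a_k]$, we deduce that
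\[
\spread(Y) \geq \spread(L(q,p')) - 3 \geq (a_1 + \cdots + a_k)/8 - 3.
\]
We again apply \eqref{Eqn:Spread}.
\end{proof}

For satellites we use Matveev's complexity, which we denote by $m(M)$. This is the least number of true vertices in an almost simple spine of $M$. The properties that we need are proved in~\cite[Sections~2.1, 2.2 and~4.2]{Matveev}.

\begin{fact}
\label{Fac:Matveev}
Suppose that $K$ is a non-trivial knot in $S^3$.
\begin{enumerate}
\item $m(X_K) \leq 4\,c(K)$.
\item If $N$ is a component of the result of cutting $X_K$ along an incompressible torus, then $m(N) \leq m(X_K)$.
\item If $K$ is hyperbolic, then $X_K$ has an ideal triangulation with $m(X_K)$ tetrahedra.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Corollary~\ref{Cor:Satellite}]
The companion torus is incompressible in $X_{K'}$, and it cuts off a copy of $X_K$. By Theorem~\ref{Thm:Exterior} and Fact~\ref{Fac:Matveev},
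\[
c(K)/21 \leq \Delta(X_K) \leq m(X_K) \leq m(X_{K'}) \leq 4\,c(K'). \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{CG}
Danny Calegari and Cameron Gordon.
Knots with small rational genus.
\emph{Comment. Math. Helv.}, 88:85--130, 2013.

\bibitem{Cha}
Jae Choon Cha.
A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$--invariants.
\emph{Comm. Pure Appl. Math.}, 69:1154--1209, 2016.

\bibitem{Greene}
Joshua Evan Greene.
Lattices, graphs, and Conway mutation.
\emph{Invent. Math.}, 192:717--750, 2013.

\bibitem{HS}
William Hobkirk and Jonathan Spreer.
The complexity of $L(3n,1)$, 2026.
arXiv:2611.41185.

\bibitem{Jackson}
Adele Jackson.
Minimal triangulation size of Seifert fibered spaces with boundary.
Preprint, 2023.

\bibitem{JR}
William Jaco and J.~Hyam Rubinstein.
Layered-triangulations of 3-manifolds, 2006.
arXiv:math/0603601.

\bibitem{JRT}
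William Jaco, J.~Hyam Rubinstein, and Stephan Tillmann.
Minimal triangulations for an infinite family of lens spaces.
\emph{J. Topol.}, 2:157--180, 2009.

\bibitem{Kauffman}
Louis H. Kauffman.
State models and the Jones polynomial.
\emph{Topology}, 26:395--407, 1987.

\bibitem{Lackenby:Volume}
Marc Lackenby.
The volume of hyperbolic alternating link complements. With an appendix by Ian Agol and Dylan Thurston.
\emph{Proc. London Math. Soc. (3)}, 88:204--224, 2004.

\bibitem{Lackenby:Satellite}
Marc Lackenby.
The crossing number of satellite knots.
\emph{Algebr. Geom. Topol.}, 14:2379--2409, 2014.

\bibitem{LP:Elliptic}
Marc Lackenby and Jessica S. Purcell.
The triangulation complexity of elliptic and sol 3-manifolds.
\emph{Math. Ann.}, 390, 2024.

\bibitem{LP:Fibred}
Marc Lackenby and Jessica S. Purcell.
The triangulation complexity of fibred 3-manifolds.
\emph{Geom. Topol.}, 28, 2024.

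\bibitem{LS}
Marc Lackenby and Saul Schleimer.
Recognising elliptic manifolds, 2022.
arXiv:2205.08802.

\bibitem{Matveev}
Sergei Matveev.
\emph{Algorithmic topology and classification of 3-manifolds}.
Springer, second edition, 2007.

\bibitem{Murasugi}
Kunio Murasugi.
Jones polynomials and classical conjectures in knot theory.
\emph{Topology}, 26:187--194, 1987.

\bibitem{NW:Genus}
Yi Ni and Zhongtao Wu.
Heegaard Floer correction terms and rational genus bounds.
\emph{Adv. Math.}, 267:360--380, 2014.

\bibitem{NW:Z2}
Yi Ni and Zhongtao Wu.
Correction terms, $\ZZ_2$--Thurston norm, and triangulations.
\emph{Topology Appl.}, 194:409--426, 2015.

\bibitem{NW:Cosmetic}
Yi Ni and Zhongtao Wu.
Cosmetic surgeries on knots in $S^3$.
\emph{J. Reine Angew. Math.}, 706:1--17, 2015.

\bibitem{OS:Graded}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary.
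\emph{Adv. Math.}, 173:179--261, 2003.

\bibitem{OS:Branched}
Peter Ozsv\'ath and Zolt\'an Szab\'o.
On the Heegaard Floer homology of branched double-covers.
\emph{Adv. Math.}, 194:1--33, 2005.

\bibitem{Thistlethwaite}
Morwen B. Thistlethwaite.
A spanning tree expansion of the Jones polynomial.
\emph{Topology}, 26:297--309, 1987.

\bibitem{Turaev}
Vladimir Turaev.
A function on the homology of 3-manifolds.
\emph{Algebr. Geom. Topol.}, 7:135--156, 2007.

\bibitem{Tutte}
W.~T. Tutte.
A contribution to the theory of chromatic polynomials.
\emph{Canad. J. Math.}, 6:80--91, 1954.

\bibitem{Weeks}
Jeff Weeks.
Computation of hyperbolic structures in knot theory.
In \emph{Handbook of knot theory}, pages 461--480. Elsevier, 2005.

\end{thebibliography}

\end{document}
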